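\documentclass[10pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\sn}{\mathsf{sn}}
\newcommand{\dist}{\mathbf{dist}}
\newcommand{\rt}{\mathsf{root}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Gcal}{\mathcal{G}}
\newcommand{\Zcal}{\mathcal{Z}}
\newcommand{\Bcal}{\mathcal{B}}

\title{Stack Layouts of Shallow Extensions\\ of Minor-Closed Graph Classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

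\begin{document}
\maketitle

\begin{abstract}
\noindent A graph $G$ has a \emph{$(c,s)$-model} in a graph $H$ if its vertices can be represented by connected sets of radius at most $s$ in $H$, so that adjacent vertices get touching sets and no vertex of $H$ is used more than $c$ times. Passing from $H$ to $G$ is known not to preserve bounded stack number (also called book thickness). We prove that $G$ does have bounded stack number when $H$ excludes a fixed minor: if $H$ is $K_t$-minor-free, then $G$ has stack number $\Ocal_t(cs^6\log(2cs))$. No bound on the degrees or on the sizes of the sets is needed. It follows that fan-planar graphs have bounded stack number, where the previous bound was logarithmic in the number of vertices. More generally, this holds for every weakly sparse first-order transduction of a proper minor-closed class. Our main combinatorial result is that every graph of Euler genus $g$ has a vertex ordering in which at most $\Ocal(r^3+gr^2)$ disjoint paths of length at most $r$ have pairwise crossing pairs of ends.
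\end{abstract}

\section{Introduction}\label{sec:intro}

The \emph{stack number} measures how well a graph can be arranged along a line. Given a linear ordering $<$ of $V(G)$, two edges $uv$ and $u'v'$ \emph{cross} if $u<u'<v<v'$. The stack number $\sn(G)$ is the least $k$ for which there are an ordering of $V(G)$ and a partition of $E(G)$ into $k$ sets, none containing two crossing edges. It is also called \emph{book thickness} or \emph{page number}, and its systematic study goes back to Bernhart and Kainen~\cite{BK}. We study the stack number of graphs obtained from minor-free graphs by local modifications, so we first make these modifications precise.

\paragraph{Shallow models.} Two vertex sets \emph{touch} if they intersect or are joined by an edge.

\begin{definition}[Models]\label{def:model}
A \emph{$(c,s)$-model} of a graph $G$ in a graph $H$ assigns to every $v\in V(G)$ a set $B_v\subseteq V(H)$ and a \emph{centre} $b_v\in B_v$ such that
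\begin{itemize}
\item every vertex of $B_v$ is joined to $b_v$ by a path of length at most $s$ in $H[B_v]$,
\item every vertex of $H$ belongs to $B_v$ for at most $c$ vertices $v$, and
\item $B_u$ and $B_v$ touch whenever $uv\in E(G)$.
\end{itemize}
\end{definition}

Such a graph $G$ is also called a \emph{$c$-congested depth-$s$ minor} of $H$~\cite{GGJPT}. In their work on bidimensionality, Baste and Thilikos~\cite{BT} use the \emph{$(c_1,c_2)$-extension} $\Gcal^{(c_1,c_2)}$ of a class $\Gcal$. A graph $G$ belongs to it if some graph $J$ can be contracted to a graph $H\in\Gcal$ using parts of size at most $c_1$, and to $G$ using parts of diameter at most $c_2$. The images in $H$ of the latter parts form a $(c_1,c_2)$-model of $G$.

\subsection{Combinatorics of stack number}

Planar graphs have stack number at most four~\cite{Y}. Graphs of bounded genus were treated by Malitz~\cite{M} and graphs of bounded treewidth by Ganley and Heath~\cite{GH}. The common generalization is due to Blankenship and Oporowski (see~\cite{Bl}).

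\begin{proposition}\label{prop:BO}
Every proper minor-closed class has bounded stack number.
\end{proposition}

Blankenship and Oporowski also conjectured that subdividing each edge a bounded number of times cannot turn a class of unbounded stack number into one of bounded stack number. Dujmovi\'c, Eppstein, Hickingbotham, Morin, and Wood~\cite{DEHMW} disproved this. In our terms, their result implies the following.

\begin{proposition}\label{prop:neg}
There are a class $\Gcal$ of bounded stack number and an integer $s$ such that the graphs with a $(1,s)$-model in a member of $\Gcal$ have unbounded stack number.
\end{proposition}

Hence Proposition~\ref{prop:BO} cannot be transferred through models as a black box. Product structure, the usual tool for such transfers~\cite{HW}, does not suffice either: Leung~\cite{L} proved that strong products of a tree and a path have unbounded stack number.

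\subsection{Beyond minor-closed classes}

Many classes that contain all graphs as minors have shallow models in minor-free graphs. In a \emph{fan-planar} drawing, the edges that cross any given edge share an endpoint and cross it from the same side. An edge may thus be crossed arbitrarily often. Hickingbotham and Wood~\cite{HW} showed that fan-planar graphs are bounded-depth minors of strong products of a planar graph with a clique of bounded size. Projecting to the planar factor gives the following.

\begin{proposition}\label{prop:fan}
There are constants $c$ and $s$ such that every fan-planar graph has a $(c,s)$-model in a planar graph.
\end{proposition}

A \emph{first-order transduction} takes a bounded number of copies of a graph, colours the vertices, defines a new edge relation by a fixed first-order formula, and passes to an induced subgraph. A class is \emph{weakly sparse} if it excludes some complete bipartite graph as a subgraph. The next result was proved by Gajarsk\'y, G{\l}adkowski, Jedelsk\'y, Pilipczuk, and Toru\'nczyk~\cite{GGJPT}. It applies, in particular, to every proper minor-closed class $\Gcal$.

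\begin{proposition}\label{prop:trans}
Let $\mathcal D$ be a weakly sparse class that is a first-order transduction of a class $\Gcal$ of bounded expansion. There is a $k$ such that every member of $\mathcal D$ has a $(k,k)$-model in a graph obtained from a member of $\Gcal$ by adding a universal vertex.
\end{proposition}

Constant bounds on the stack number have been published for $1$-planar graphs~\cite{BBKR}, and for graphs whose crossings are confined to small faces of a planar skeleton, including $k$-map graphs~\cite{BDGGMR,Br}. Brandenburg~\cite{Br} lists fan-planar graphs among the classes that remain to be treated. The best general bound we know of is due to Dujmovi\'c and Frati~\cite{DF}: $n$-vertex graphs of bounded layered treewidth have stack number $\Ocal(\log n)$. By~\cite{HW}, this covers fan-planar graphs. It also covers the two classes considered in~\cite{DF}:
\begin{itemize}
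\item \emph{$(g,k)$-planar graphs}, which can be drawn on a surface of Euler genus at most $g$ with at most $k$ crossings per edge, and
\item \emph{$(g,d)$-map graphs}, whose vertices are faces of a graph on such a surface, at most $d$ of them meeting at a point, with two faces adjacent when they meet.
\end{itemize}

\subsection{Our contribution}

\paragraph{Our main result.} We remove the dependence on $n$ for all shallow models in all proper minor-closed classes.

\begin{theorem}\label{thm:main}
For every $t$ there is a constant $a_t$ such that, for all positive integers $c$ and $s$, every graph with a $(c,s)$-model in a $K_t$-minor-free graph has stack number at most $a_t\cdot cs^6\log(2cs)$.
\end{theorem}

The dependence on $c$ is optimal up to the logarithm, because $K_c$ has a $(c,0)$-model in $K_1$ and has stack number $\Omega(c)$. To get around Proposition~\ref{prop:neg}, we control short paths in place of edges.

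\begin{definition}[Twists]\label{def:twist}
Let $<$ be an ordering of $V(G)$. An \emph{$r$-twist} of size $m$ is a family of pairwise vertex-disjoint paths $P_1,\dots,P_m$ of length at most $r$, where $P_j$ has ends $u_j$ and $v_j$ and
\[u_1<\dots<u_m<v_1<\dots<v_m.\]
We denote by $\tau_r(G)$ the least positive integer $\tau$ such that some ordering of $V(G)$ has no $r$-twist of size greater than $\tau$.
\end{definition}

Having $\tau_r$ bounded for every $r$ is preserved by shallow models and by the operations of the graph minor structure theorem. The substance of Theorem~\ref{thm:main} is therefore the following.

\begin{theorem}\label{thm:surf}
If $G$ has Euler genus at most $g$ and $r\geq1$, then $\tau_r(G)=\Ocal(r^3+gr^2)$.
\end{theorem}

\paragraph{Consequences.} The following is derived in Section~\ref{sec:main}.

\begin{corollary}\label{cor}
Let $\Gcal$ be a proper minor-closed class. The following classes have bounded stack number:
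\begin{enumerate}
\item every weakly sparse first-order transduction of $\Gcal$;
\item the fan-planar graphs;
\item $\Gcal^{(c_1,c_2)}$, for all fixed $c_1$ and $c_2$;
\item the $(g,d)$-map graphs and the $(g,k)$-planar graphs, for all fixed $g$, $d$, and $k$.
\end{enumerate}
\end{corollary}

The first item also gives a test for non-transducibility. For instance, together with~\cite{L}, it shows that the strong products of trees and paths are not a transduction of any proper minor-closed class.

\paragraph{The method.} Our setting builds on the extensions of Baste and Thilikos~\cite{BT}, and part of our proof resembles their argument. They view the vertices of a distorted graph as ``clouds'' of bounded diameter in a host graph. They place ``capitals'' farther apart than this diameter and grow around each a country that contains every cloud meeting the capital. In this analogy, our clouds are short paths, the capitals are curves, and the countries are what we call \emph{ribbons}. The layout reverses its direction across each capital, so the clouds that cross it become nested.

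The main difficulty is that one vertex of the host may lie on arbitrarily many relevant paths, as happens for fans. A country therefore has to be grown in a particular order of priority (Lemma~\ref{lem:ribbon}), and the capitals have to be chosen recursively. The recursion borrows two classical devices. One is to advance a short boundary until it has no shortcut, as in the proof of the planar separator theorem in~\cite{AST}. The other is to fold a strip into three with the middle one reversed, as in Peano's curve. We do not use Proposition~\ref{prop:BO} or its special cases.

\medskip
Section~\ref{sec:prel} contains definitions and basic facts on twists. Section~\ref{sec:main} deduces Theorem~\ref{thm:main} from Theorem~\ref{thm:surf}, which is proved in Section~\ref{sec:surf}. Section~\ref{sec:concl} lists some open problems.

\section{Definitions and preliminaries}\label{sec:prel}

Graphs are finite and simple. We write $[a,b]=\{a,\dots,b\}$ and $[n]=[1,n]$. The \emph{length} of a path or walk is its number of edges, and $\dist_G$ is the corresponding distance. A \emph{breadth-first forest} from a vertex set $S$ has the vertices of $S$ as its roots and joins every other vertex to $S$ by a shortest path.

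For a fixed ordering, the crossing relation on edges defines a circle graph whose cliques are the $1$-twists. Davies~\cite{Da} proved that circle graphs with clique number at most $\omega$ have chromatic number $\Ocal(\omega\log 2\omega)$. This gives the following.

\begin{proposition}\label{prop:davies}
For every graph $G$, $\sn(G)=\Ocal\big(\tau_1(G)\log(2\tau_1(G))\big)$.
\end{proposition}

\begin{lemma}\label{lem:cong}
Let $<$ be an ordering of $V(H)$ that attains $\tau_R(H)$. Let $W_1,\dots,W_m$ be walks of length at most $R$, where $W_j$ has ends $u_j,v_j$ and $u_1\leq\dots\leq u_m\leq v_1\leq\dots\leq v_m$. If every vertex lies on at most $c$ of the walks, then $m\leq c(R+1)\tau_R(H)$.
\end{lemma}

\begin{proof}
Each walk meets at most $c(R+1)$ of the walks, itself included. We can therefore greedily select at least $m/(c(R+1))$ pairwise disjoint ones. If only one is selected, we are done since $\tau_R(H)\geq 1$. Otherwise, consecutive terms in the chain of their ends belong to different walks, so all inequalities are strict. Replacing each selected walk by a path gives an $R$-twist.
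\end{proof}

\begin{lemma}\label{lem:model}
If $G$ has a $(c,s)$-model in $H$ and $R=r(2s+1)$, then $\tau_r(G)\leq c(R+1)\tau_R(H)$.
\end{lemma}

\begin{proof}
Take an ordering of $V(H)$ that attains $\tau_R(H)$, and order $V(G)$ by centres, breaking ties arbitrarily. A path $P$ of an $r$-twist of $G$ yields a walk of length at most $R$ between the centres of its ends, inside $\bigcup_{v\in V(P)}B_v$. The paths of the twist are disjoint, so each vertex of $H$ lies on at most $c$ of these walks. Now apply Lemma~\ref{lem:cong}.
\end{proof}

The \emph{torso} at a node of a tree-decomposition is the graph induced by its bag, with its intersection with each neighbouring bag made into a clique.

\begin{definition}[Almost embeddable graphs]
A graph $G$ is \emph{$k$-almost embeddable} if, after deleting at most $k$ vertices, it can be written as $G_0\cup G_1\cup\dots\cup G_p$ with $p\leq k$ as follows. The graph $G_0$ is embedded in a surface of Euler genus at most $k$ and avoids the interiors of disjoint closed discs $\Delta_1,\dots,\Delta_p$. The graphs $G_1,\dots,G_p$ are pairwise disjoint. For each $i\in[p]$, the common vertices of $G_0$ and $G_i$ lie on the boundary of $\Delta_i$, say in the order $x_1,\dots,x_n$, and $G_i$ has a path-decomposition $(Y_1,\dots,Y_n)$ with $x_j\in Y_j$ and $|Y_j|\leq k$ for all $j$.
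\end{definition}

We use the structure theorem of Robertson and Seymour~\cite{RS} (see also~\cite[Chapter~12]{Di}).

\begin{proposition}\label{prop:RS}
For every $t$ there is a $k$ such that every $K_t$-minor-free graph has a tree-decomposition whose torsos are $k$-almost embeddable.
\end{proposition}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

In this section we assume Theorem~\ref{thm:surf}. The first lemma allows us to model the graphs $G_1,\dots,G_p$ inside their discs.

\begin{lemma}\label{lem:vortex}
Let $\mathcal I$ be a family of non-empty intervals of $[n]$ covering each point at most $k$ times. There is a graph $O$ on $[n]$, with no two edges crossing in the natural ordering, such that for every $I\in\mathcal I$ all points of $I$ are within distance $2k$ of $\min I$ in $O[I]$.
\end{lemma}

\begin{proof}
Given a labelling $\ell$ of $[n]$, call $j\in I$ a \emph{record} of $I$ if no earlier point of $I$ has a smaller label. We first show, by induction on $k$, that there is a labelling $\ell:[n]\to[0,k]$ for which every $I\in\mathcal I$ has at most $k$ records. For $k=0$ take $\ell=0$.

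For $k\geq1$ let $p_1=1$. As long as possible, let $p_{i+1}$ be the first point after $p_i$ that shares no interval of $\mathcal I$ with $p_i$. Give these points label $0$. Each interval contains at most one of them. A maximal run $J$ of other points is covered by an interval containing the preceding $p_i$. Hence the intersections with $J$ of the intervals that \emph{start} in $J$ cover each point at most $k-1$ times. Label $J$ by induction for this family, using the labels $[1,k]$. An interval that starts at some $p_i$ has one record. An interval that starts in $J$ has at most $k-1$ records in $J$ and at most one after $J$.

Now join $i<j$ in $O$ if every point strictly between them has label greater than $\ell(i)$ and at least $\ell(j)$. Two edges $ij$ and $i'j'$ with $i<i'<j<j'$ would give $\ell(i')\geq\ell(j)>\ell(i')$, so no edges cross. A point of $I$ that is not a record is adjacent to the nearest earlier point with a smaller label, and that point lies in $I$. Thus every point of $I$ reaches a record in at most $k$ steps. Finally, consecutive records are adjacent, and the first record is $\min I$.
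\end{proof}

\begin{lemma}\label{lem:almost}
If $G$ is $k$-almost embeddable, then $\tau_r(G)=\Ocal_k(r^4)$.
\end{lemma}

\begin{proof}
The deleted vertices meet at most $k$ paths of a twist, so we may assume that $G=G_0\cup\dots\cup G_p$. For each $i\in[p]$, apply Lemma~\ref{lem:vortex} to the intervals $\{j: v\in Y_j\}$, $v\in V(G_i)$, and draw the resulting graph in $\Delta_i$ on the vertices $x_1,\dots,x_n$. This extends $G_0$ to a graph $H$ on the same surface. Put $B_v=\{x_j:v\in Y_j\}$ for $v\in V(G_i)$, and $B_v=\{v\}$ for the remaining vertices. Every $v\in V(G_0)$ belongs to $B_v$, and the ends of an edge of $G_i$ get intersecting sets. So this is a $(k,2k)$-model of $G$ in $H$, and the bound follows from Lemma~\ref{lem:model} and Theorem~\ref{thm:surf}.
\end{proof}

As in~\cite{GH,Bl}, we handle tree-decompositions by giving each subtree an interval of the ordering.

\begin{lemma}\label{lem:sum}
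Suppose that $G$ has a tree-decomposition in which every torso $T$ is $d$-degenerate and has $\tau_{r+2}(T)\leq\tau$. Then $\tau_r(G)\leq d+1+(d+2)(r+3)\tau$.
\end{lemma}

\begin{proof}
Root the decomposition and assume that its bags are non-empty. For a node $x$, let $T_x$ be its torso and let $S_x$ be the intersection of its bag with that of its parent, with $S_x=\emptyset$ at the root. Let $U_x$ be the union of the bags in the subtree of $x$, minus $S_x$. All neighbours of $U_x$ outside $U_x$ lie in $S_x$.

Fix a degeneracy ordering of $T_x$. For $a\in V(T_x)$, let $N_a$ consist of $a$ and its at most $d$ earlier neighbours. For each child $y$ of $x$, the clique $S_y$ is contained in some $N_a$, and we assign $y$ to one such $a$. In particular $|S_y|\leq d+1$. The \emph{block} of $a$ is the union of $\{a\}\setminus S_x$ and the sets $U_y$ of the children assigned to $a$. The blocks partition $U_x$. Order them according to an ordering of $V(T_x)$ that attains $\tau_{r+2}(T_x)$. Within a block, make each $U_y$ an interval and order it recursively.

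Consider an $r$-twist, and let $x$ be a deepest node such that $U_x$ contains both ends of one of its paths. As $U_x$ is an interval, every path of the twist has an end in $U_x$. Discard the at most $d+1$ paths that meet $S_x$. Each remaining path $P$ lies in $U_x$, and it meets $V(T_x)$ by the choice of $x$. Its vertices in $V(T_x)$, taken in order, form a path of $T_x$.

If an end of $P$ is in the block of $a$, then the first vertex of $V(T_x)$ on $P$, starting from that end, belongs to $N_a$. We thus obtain a walk of length at most $r+2$ in $T_x$ between the vertices whose blocks contain the ends of $P$. A vertex $a$ lies on at most $1+|N_a|\leq d+2$ of these walks. Lemma~\ref{lem:cong} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
An $n$-vertex subgraph of a $k$-almost embeddable graph has $\Ocal(kn)$ edges, so such graphs are $\Ocal(k)$-degenerate. By Proposition~\ref{prop:RS} and Lemmas~\ref{lem:almost} and~\ref{lem:sum}, every $K_t$-minor-free graph $H$ has $\tau_r(H)=\Ocal_t(r^5)$. If $G$ has a $(c,s)$-model in $H$, then Lemma~\ref{lem:model} gives $\tau_1(G)=\Ocal_t(cs^6)$. Now apply Proposition~\ref{prop:davies}.
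\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Adding a vertex to a $K_t$-minor-free graph gives a $K_{t+1}$-minor-free graph, so item~1 follows from Proposition~\ref{prop:trans}. Item~2 follows from Proposition~\ref{prop:fan}, and item~3 from the discussion after Definition~\ref{def:model}.

A $(g,d)$-map graph has a $(d,1)$-model in the vertex--face incidence graph of its map: represent a face by its closed neighbourhood. For a $(g,k)$-planar graph, orient the edges and replace the crossings by vertices. Representing $v$ by itself and the crossings on its outgoing edges gives a $(2,k)$-model. In both cases the host has Euler genus at most $g$.
\end{proof}

\section{Proof of Theorem~\ref{thm:surf}}\label{sec:surf}

The parameter $\tau_r$ does not increase under taking subgraphs. After adding vertices and edges, we may therefore work with a triangulation $H$ of a closed surface $\Sigma$ of Euler genus $g$. We fix $r$, call a path \emph{short} if its length is at most $r$, and put
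\[L=4r+3,\qquad h=r(r+1),\qquad w=4r+1+4r(h+1).\]

To \emph{cut} $\Sigma$ along a set of edges, take the faces of $H$ as disjoint triangles and glue them along all other edges. A cut edge has two copies, called its \emph{sides}, and each side belongs to one face. A vertex incident with $j\geq1$ cut edges has $j$ copies, all on the boundary. The remaining vertices are \emph{inner}, and we identify each with its only copy. A \emph{disc} will always be a component of such a cut surface that is homeomorphic to a closed disc. Its boundary is a cycle of sides. A path of $H$ that starts at an inner vertex of a disc can be followed in that disc up to its first vertex that is not inner.

An \emph{ear} of a disc is a path that has two distinct ends on the boundary, and has no other vertex and no edge there. Cutting along an ear gives two discs, each with fewer faces. Cutting along a tree that meets the boundary in exactly one vertex leaves a disc, whose boundary now also walks around the tree.

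\subsection{Ribbons}

\begin{definition}[Ribbons]\label{def:ribbon}
Let $\Gamma$ be a path of $H$. Let $F$ be a forest of $H$ that contains $V(\Gamma)$ and has exactly one vertex of $\Gamma$ in each component. The \emph{hair} of $u\in V(F)$ is the path of $F$ from $u$ to $\Gamma$, and $\rt(u)$ is its end on $\Gamma$. The \emph{span} of a path with ends $u,v\in V(F)$ is the subpath of $\Gamma$ between $\rt(u)$ and $\rt(v)$.

We call $(\Gamma,F)$ a \emph{ribbon} of \emph{width} $w'$ with \emph{exceptional set} $X\subseteq V(H)$ if all hairs have length at most $h$ and, for every family of pairwise disjoint short paths of $H$ that meet $\Gamma$ and avoid $X$,
\begin{itemize}
\item[(R1)] all vertices of these paths belong to $F$, and
\item[(R2)] every vertex of $\Gamma$ lies in the span of at most $w'$ of these paths.
\end{itemize}
\end{definition}

In our applications $\Gamma$ is continued by one more edge at each end, and we cut along these two edges and along $\Gamma\cup F$. The sides of the edges of $\Gamma\cup F$ then form two boundary paths, the \emph{banks} of the ribbon. Each bank follows $\Gamma$ and walks around the subtrees of $F$ that it meets. The following is immediate.

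\begin{observation}\label{obs:bank}
Along a bank, the roots of the vertices move monotonically along $\Gamma$. The two sides of an edge $e$ of $F$ lie on the same bank, and every vertex of the bank between them is a copy of a vertex whose hair contains $e$.
\end{observation}

We will always direct the two banks \emph{oppositely}, meaning that they follow $\Gamma$ in opposite directions. The next lemma finds a ribbon between any two boundary paths that are far apart. We allow the ribbon to be empty.

\begin{lemma}\label{lem:ribbon}
Let $D$ be a disc whose boundary consists of two disjoint paths $A$ and $B$, possibly single vertices, and two paths $E_1$ and $E_2$ joining them. Let $q\geq r$ and suppose that $\dist_D(A,B)\geq r+q+2$. Then there are an ear $\gamma$ from $E_1$ to $E_2$ and a ribbon $(\Gamma,F)$ of width $w$ such that
\begin{itemize}
\item $\dist_D(\gamma,A)>r$ and $\dist_D(\gamma,B)>q$,
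\item $\Gamma$ is $\gamma$ without its ends, and $F$ consists of inner vertices of $D$ within distance $r$ of $\Gamma$ in $D$, and
\item the exceptional set consists of the vertices of $H$ that have a copy on $E_1\cup E_2$.
\end{itemize}
\end{lemma}

\begin{proof}
For $x\in V(D)$ let $\alpha(x)=\dist_D(x,A)-r$, $\beta(x)=\dist_D(x,B)-q$, and
\[\lambda(x)=\min\{1,\alpha(x),\beta(x)\}.\]
For a path $Q$, let $\lambda(Q)$ be the minimum of $\lambda$ on $Q$. Let $M=\{x:\lambda(x)=1\}$.

Consider the edges with exactly one end in $\{x:\alpha(x)\leq0\}$. Every face has zero or two of them, $E_1$ has an odd number, and $A$ and $B$ have none. Hence some sequence of these edges, consecutive ones sharing a face, leads from $E_1$ to $E_2$. Their ends with $\alpha=1$ form a walk, and this walk lies in $M$ because $\dist_D(A,B)\geq r+q+2$.

Let $\gamma$ be a shortest path from $E_1$ to $E_2$ in $D[M]$. It is an ear at the required distances from $A$ and $B$. Let $\Gamma$ be $\gamma$ without its ends. If $\Gamma$ is empty, we are done.

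Let $D^\circ$ be the graph induced by the inner vertices of $D$, and let $Z$ be the set of vertices within distance $r$ of $\Gamma$ in $D^\circ$. For $u\in Z$ define
\[\mu(u)=\max\{\lambda(Q): Q\text{ is a short path from $u$ to $\Gamma$ in }D^\circ\}.\]
Then $1-r\leq\mu(u)\leq\lambda(u)$. Put $Z_i=\{u\in Z:\mu(u)\geq i\}$ for $i\in[1-r,1]$, and $Z_2=V(\Gamma)$. If $u\in Z_i$ with $i\leq 1$, then a path attaining $\mu(u)$ lies in $Z_i$. So every vertex of $Z_i$ is within distance $r$ of $Z_{i+1}$ in $D^\circ[Z_i]$. Let $F$ be the union, over $i\in[1-r,1]$, of breadth-first forests from $Z_{i+1}$ in $D^\circ[Z_i]$. Then $V(F)=Z$, and the hair $Q_u$ of $u$ has the following properties:
\begin{equation}\label{eq:hair}
\lambda(Q_u)\geq\mu(u),\qquad |E(Q_u)|\leq h,\qquad\text{and}\qquad |E(Q_u)|\leq r\ \text{ if }\mu(u)=1.
\end{equation}

A short path of $H$ that meets $\Gamma$ and avoids the exceptional set cannot reach the boundary of $D$, because $A$ and $B$ are too far from $\Gamma$. It therefore lies in $D^\circ$, and so in $Z$. This proves (R1).

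For (R2), fix $p\in V(\Gamma)$ and a family of such paths, pairwise disjoint, whose spans contain $p$. Let $P$ be one of them, with ends $u,v$, and let $z_1,\dots,z_k$ be its vertices on $\Gamma$ in order from $u$. On $\Gamma$, the vertex $p$ lies weakly between two consecutive terms of $\rt(u),z_1,\dots,z_k,\rt(v)$. We define a subpath $P'$ of $P$ and a path $Q$ as follows.
\begin{itemize}
\item If these terms are $\rt(u)$ and $z_1$, let $P'$ be the subpath from $z_1$ to $u$ and let $Q=Q_u$. The case of $z_k$ and $\rt(v)$ is symmetric.
\item If they are $z_i$ and $z_{i+1}$, let $P'$ be the subpath from $z_i$ to the predecessor of $z_{i+1}$, and let $Q$ be the next edge of $P$.
\end{itemize}
In both cases $P'$ starts at a vertex $x$ of $\Gamma$ and has no other vertex on $\gamma$. The path $Q$ continues it to a vertex $y$ of $\Gamma$ and has no internal vertex on $\gamma$. The vertex $p$ is weakly between $x$ and $y$. By~\eqref{eq:hair}, we have $\lambda(Q)\geq\lambda(P')$ and $|E(Q)|\leq h$.

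If $\lambda(P')=1$, then $P'$ followed by $Q$ is a walk of length at most $2r$ in $D[M]$. Since $\gamma$ is a shortest path, $x$ is then within distance $2r$ of $p$ along $\Gamma$. Discard all paths whose vertex $x$ is that close to $p$. There are at most $4r+1$ of them.

Every remaining path has $\ell:=\lambda(P')\in[1-r,0]$. Classify these paths by the value of $\ell$, by the component of $\Gamma-p$ containing $x$, and by a choice of one of $\alpha,\beta$ that takes the value $\ell$ on $P'$. There are at most $4r$ classes. It remains to show that each has at most $h+1$ members.

Take a class, say one for $\alpha$; the argument for $\beta$ is the same with $B$ in place of $A$. Denote its data by $P'_j,Q_j,x_j,y_j$, with $x_1$ farthest from $p$. Let $R_j$ follow $P'_j$ from $x_j$ to a vertex with $\alpha=\ell$, and then follow a shortest path to $A$. All vertices added in the second stage have $\lambda<\ell$. Hence $R_j$ meets $\gamma$ only at $x_j$. It follows that $R_j$, $P'_j$, and $Q_j$ all lie in the disc $D_A$ that $\gamma$ cuts off together with $A$.

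Let $j\geq2$. On the boundary of $D_A$, the pair $x_1,y_1$ separates $x_j$ from $A$. So $R_j$ meets $P'_1\cup Q_1$. A common vertex has $\lambda\geq\ell$, so it belongs to $P'_j$, and therefore not to $P'_1$. Thus the pairwise disjoint paths $P'_j$, $j\geq2$, all meet $V(Q_1)\setminus V(P'_1)$. This set has at most $h$ vertices, as required.
\end{proof}

\subsection{Skeletons}

We now cut $\Sigma$ into discs along paths that are far from each other. Readers interested only in planar hosts may skip this subsection and take, in Lemma~\ref{lem:skeleton}, a facial triangle $C$ with $X=V(C)$ and any directions.

\begin{definition}[Skeletons]
A \emph{skeleton} is a pair $(C,X)$, where $C$ is a connected subgraph of $H$ and $\emptyset\neq X\subseteq V(C)$, such that
\begin{itemize}
\item[(S1)] every vertex of $C-X$ has degree two in $C$, and
\item[(S2)] if $x,y\in V(C)\setminus X$ and $\dist_H(x,y)\leq2r$, then $\dist_{C-X}(x,y)\leq2r$.
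\end{itemize}
The components of $C-X$ are paths, and we call them the \emph{cores} of the skeleton.
\end{definition}

\begin{observation}\label{obs:attach}
Let $(C,X)$ and $(Y,X_Y)$ be skeletons such that $Y$ meets $C$ and every vertex of $Y-X_Y$ is at distance more than $2r$ from $C$ in $H$. Let $X'$ consist of $X\cup X_Y$ and all vertices within distance $r$, in $C-X$, of a vertex of $Y$. Then $(C\cup Y,X')$ is a skeleton.
\end{observation}

Indeed, (S1) is clear. For (S2), note that a subpath of an old core that has both ends outside $X'$ and meets $X'$ has length at least $2r+2$. We call this operation an \emph{attachment}. In every attachment below, $|X_Y|=\Ocal(r)$, and $Y$ has at most two cores and at most two vertices on $C$. So an attachment adds $\Ocal(r)$ vertices to $X$ and at most four cores.

When the sides on the boundary of a disc are directed, a \emph{turning point} is a boundary vertex that is a source or a sink. A disc has an even number of turning points.

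\begin{lemma}\label{lem:skeleton}
There is a skeleton $(C,X)$ with $|X|=\Ocal((g+1)r^2)$ and $\Ocal((g+1)r)$ cores such that cutting along $C$ gives only discs. Moreover, the sides can be directed so that
\begin{itemize}
\item[\rm(D1)] for each $v\in V(C)\setminus X$, no copy of $v$ is a turning point, and the two sides of each edge of $C$ at $v$ have opposite directions, and
\item[\rm(D2)] every disc has at most two turning points.
\end{itemize}
\end{lemma}

\begin{proof}
Start with a facial triangle $C$ and $X=V(C)$. The construction has two phases.

\smallskip\noindent\emph{Phase 1: obtaining discs.} This is a variant of the usual construction of a cut graph from shortest paths (see, e.g.,~\cite{EW}). Let $\Zcal$ and $\Zcal(C)$ be the cycle spaces of $H$ and $C$ over $\mathbb Z_2$, and let $\Bcal$ be the span of the facial triangles of $H$. Then $\dim\Zcal/\Bcal=g$. A walk with both ends in $C$, closed up by any walk in $C$, has a well-defined class in $\Zcal/(\Zcal(C)+\Bcal)$. Classes add under concatenation. Call the walk \emph{new} if its class is non-zero.

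Suppose that $\Zcal(C)+\Bcal\neq\Zcal$. For each vertex $x$, fix a shortest path $P_x$ from $x$ to $C$. Take a cycle outside $\Zcal(C)+\Bcal$ and insert at each of its vertices $x$ a detour along $P_x$ and back. This shows that, for some edge $xy$, the walk formed by $P_x$, $xy$, and $P_y$ is new. Attach $Y=P_x$, where $X_Y$ consists of $x$ and the vertices of $P_x$ within distance $2r$ of $C$. The resulting graph $C'$ has the same cycle space as $C$.

The walk $W$ formed by $xy$ and $P_y$ is new with respect to $C'$. Call a vertex $z$ of $W$ \emph{near} if $\dist_H(z,C')\leq2r$, and let $R_z$ be its path in a fixed breadth-first forest from $V(C')$. Both ends of $W$ are near, and so is $y$. Insert a detour along $R_z$ at every near vertex $z$. We find near vertices $z,z'$, with no near vertex between them on $W$, such that $R_z$, the segment of $W$ from $z$ to $z'$, and $R_{z'}$ form a new walk. Attach their union, with $X_Y=V(R_z)\cup V(R_{z'})$.

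In both attachments $Y-X_Y$ is empty or a shortest path of $H$, so Observation~\ref{obs:attach} applies. Together they increase $\dim(\Zcal(C)+\Bcal)$, and they increase $|E(C)|-|V(C)|$ by at most one. After at most $g$ rounds we have $\Zcal(C)+\Bcal=\Zcal$.

Let $f$ be the number of faces of $C$. The elements of $\Zcal(C)\cap\Bcal$ are the boundaries of the unions of these faces. Hence $f-1=|E(C)|-|V(C)|+1-g$. So Euler's formula holds with equality for $C$, and all its faces are open discs.

Direct the sides along each core and its two incident edges as required by (D1), and direct the other sides arbitrarily. All turning points are copies of vertices of $X$. Their number is therefore at most
\[\sum_{x\in X}\deg_C(x)=2|X|+2\big(|E(C)|-|V(C)|\big)=\Ocal((g+1)r).\]

\smallskip\noindent\emph{Phase 2: separating turning points.} Let $D$ be a disc with $n\geq4$ turning points. Partition its boundary vertices into $n$ cyclic intervals, each starting at a turning point and ending just before the next, and index them by $\mathbb Z_n$. Take a breadth-first forest of $D$ from its boundary. Label every vertex by the interval containing its root, and call its distance to the boundary its \emph{depth}.

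Some edge $xy$ has labels that are neither equal nor consecutive. Otherwise each oriented edge would have a label increment in $\{-1,0,1\}$. As $n\geq4$, the increments would sum to $0$ around each face, whereas they sum to $n$ around the boundary. Let $P$ and $P'$ be the paths of the forest from $x$ and $y$ to their roots $a$ and $b$. These paths are disjoint.

We define an ear $\gamma$ from $a$ to $b$. If $x$ has depth at most $2r$, let $\gamma$ consist of $P$, $xy$, and $P'$, and let $X_Y=V(\gamma)$. Otherwise, among the vertices of $P$ that have depth more than $2r$ and are within distance $2r$ of $P'$ in $D$, let $x'$ have the least depth. A shortest path $R$ from $x'$ to $P'$ avoids the boundary. Let $x''$ be the last vertex of $R$ that lies on $P$ between $a$ and $x'$. Let $\gamma$ follow $P$ from $a$ to $x''$, then $R$ to $P'$, and then $P'$ to $b$. Let $X_Y$ consist of the vertices of the middle part and the vertices of $\gamma$ of depth at most $2r$.

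Let $Y$ be the image of $\gamma$ in $H$. The vertices of $Y-X_Y$ have depth more than $2r$. So they are at distance more than $2r$ from $C$, and paths of $H$ of length at most $2r$ starting at them stay inside $D$. They form at most two shortest paths of $D$, one in $P$ and one in $P'$. By the choice of $x'$, these two paths are at distance more than $2r$ from each other. Hence we may attach $(Y,X_Y)$. This cuts $D$ into two discs.

Call a side \emph{positive} or \emph{negative} according to its direction relative to a fixed orientation of $D$. Let $i$ and $i+d$ be the labels of $a$ and $b$, where $2\leq d\leq n-2$. Give all sides of $\gamma$ the sign of the directed boundary path between the turning points $i$ and $i+1$. Then the two sides of each edge of $\gamma$ are opposite, so (D1) is preserved. The two new discs have $n_1\leq d+1$ and $n_2\leq n-d+1$ turning points. As these numbers are even, $n_1,n_2\leq n-2$, and also $n_1+n_2\leq n+2$.

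It follows that the sum of $\max\{0,n-3\}$ over all discs decreases. So (D2) holds after $\Ocal((g+1)r)$ attachments, and the bounds on $|X|$ and on the number of cores follow.
\end{proof}

\subsection{Provinces inside provinces}

We order the faces of $H$ by subdividing discs recursively, so that every disc becomes an interval. The directed parts of a boundary record the order in which their faces must appear. The undirected parts impose no order, but we keep them of bounded length.

\begin{definition}[Provinces]\label{def:prov}
A \emph{province} is a disc, some of whose boundary sides are directed, that satisfies one of the following conditions.
\begin{itemize}
\item[(P1)] The directed sides form at most one directed path, and the number of undirected sides is between $1$ and $2L$.
\item[(P2)] The directed sides form two vertex-disjoint directed paths, one clockwise and one counterclockwise, and each of the two boundary paths between them has length at most $L$.
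\end{itemize}
The directed paths are the \emph{arcs} of the province, and the components formed by the undirected sides are its \emph{gaps}. A province is \emph{full} if it has exactly $2L$ undirected sides.
\end{definition}

Under (P2), both arcs start at the same gap and end at the other.

\begin{lemma}\label{lem:split}
Every province $D$ with more than one face can be cut into a sequence of two or three provinces, its \emph{children}, with the following properties.
\begin{enumerate}
\item Directed sides of $D$ keep their directions. If $\sigma$ precedes $\sigma'$ on an arc of $D$, then the child containing $\sigma$ does not come after the child containing $\sigma'$.
\item Every arc of a child is a subpath of an arc of $D$, or is \emph{new}. New arcs come in pairs. A pair consists of the two boundary paths created by cutting along an ear $\gamma$ and a forest $F$ given by Lemma~\ref{lem:ribbon}, and they are directed oppositely. The corresponding ribbon uses only inner vertices of $D$, and its exceptional set has size at most $2L+2$.
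\end{enumerate}
\end{lemma}

\begin{proof}
We begin with a general remark. Suppose we cut $D$ along an ear, leave the new sides undirected, and no arc has both ends of the ear as internal vertices. Then each of the two discs receives at most one subpath of each arc. If both arcs are divided, their initial parts lie in the same disc. So the discs can be ordered as in item~1. Moreover, a disc that receives parts of both arcs has an entire gap of $D$ between them. For such a cut, only the bounds on the undirected sides remain to be checked.

We use one of three procedures.

\smallskip\noindent\emph{1. The advance procedure} applies when $D$ is not full. Choose a gap $E$, of length less than $L$ if (P2) holds. Let $xy$ be a side in $E$ and let $xyz$ be its face.

If $z$ is inner, cut along the ear $xzy$. One child is a triangle with three undirected sides. In the other, $E$ has grown by one side.

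If $z$ is on the boundary, then $xz$ or $yz$ is an ear, because $D$ has more than one face. Cut along it. This ear has an end on $E$, so the remark applies, and each child has at most $2L$ undirected sides. If a child has two arcs, then one of its gaps is the gap of $D$ other than $E$. Its other gap consists of the ear and sides of $E$, and so has length at most $L$.

\smallskip
From now on $D$ is full. We divide its boundary into paths $A,B,E_1,E_2$ as in Lemma~\ref{lem:ribbon}, where $E_1$ and $E_2$ are undirected and have length $L$. If $D$ has two arcs, these are $A$ and $B$. If it has one arc, this is $A$, and $B$ is the middle vertex of the gap. If it has none, $A$ and $B$ are opposite vertices of the boundary. We name $E_1$ and $E_2$ so that all arcs are directed from $E_1$ to $E_2$.

\smallskip\noindent\emph{2. The shortcut procedure} applies when $\dist_D(A,B)<L$. Define $\eta$ on the boundary to be $0$ on $A$, $L$ on $B$, and the distance from $A$ along $E_i$ on $E_i$. A shortest path from $A$ to $B$ decomposes into boundary sides and ears, and $\eta$ changes by at most one along a side. So some ear, from $x$ to $y$ say, has length less than $\eta(y)-\eta(x)$. Cut along it. Its ends do not lie on the same arc, so the remark applies.

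Each of the two boundary paths between $x$ and $y$ has at least $\eta(y)-\eta(x)$ undirected sides. Each child replaces one of these paths by the ear, so it has fewer than $2L$ undirected sides. If a child has two arcs, one of its gaps is a gap of $D$ and has length $L$, and hence the other is shorter.

\smallskip\noindent\emph{3. The fold procedure} applies when $\dist_D(A,B)\geq L=4r+3$. Apply Lemma~\ref{lem:ribbon} with $q=3r+1$, and cut along the resulting ear and forest. Let $D_1$ be the disc containing $A$, and let $D'$ be the one containing $B$. The new boundary path $A'$ of $D'$ satisfies $\dist_{D'}(A',B)\geq(3r+2)-r=2r+2$. So we can apply Lemma~\ref{lem:ribbon} to $D'$, $A'$, and $B$ with $q=r$, and cut again. This gives a disc $D_2$ containing $A'$ and a disc $D_3$ containing $B$.

Direct the new boundary paths of $D_1$ and $D_3$ from $E_1$ to $E_2$. Direct both new boundary paths of $D_2$ from $E_2$ to $E_1$. Then each pair of new arcs is directed oppositely. The undirected sides of each $D_i$ form a subpath of $E_1$ and a subpath of $E_2$, both of positive length, and all its arcs run the same way between them. So $D_1,D_2,D_3$ are provinces. No arc of $D$ is divided, and both exceptional sets come from $E_1\cup E_2$.
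\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:surf}]
Let $(C,X)$ and the directions be as in Lemma~\ref{lem:skeleton}. Take a breadth-first forest of $H-X$ from $V(C)\setminus X$, truncated at depth $r$. For a core $\Gamma$, let $F_\Gamma$ consist of the trees rooted on $\Gamma$.

\begin{claim}\label{cl:core}
Each $(\Gamma,F_\Gamma)$ is a ribbon of width $4r+1$ with exceptional set $X$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{cl:core}]
Let $P$ be a short path that avoids $X$ and contains a vertex $x$ of $\Gamma$. Every vertex of $P$ is in the forest, and its root is within distance $2r$ of $x$ in $H$. By (S2), this root lies on $\Gamma$, within distance $2r$ of $x$ along $\Gamma$. This gives (R1). It also gives (R2), since the span of $P$ can contain a vertex $p$ only if $x$ is within distance $2r$ of $p$ along $\Gamma$.
\end{proof}

Cut $\Sigma$ along $C$ and all the forests $F_\Gamma$. The components are discs. By (D1), the sides of the forests are inserted at vertices that are not turning points, and we direct them so as to create no turning point. The banks of each $(\Gamma,F_\Gamma)$ are then directed oppositely.

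In each disc, select the turning points. If there are none, select one copy of a vertex of $X$, which exists by (S1). Erase the directions of the sides incident with the selected vertices. These sides have an end in $X$, so they lie on no bank. By (D2), every disc is now a province. We call these provinces \emph{initial}.

Apply Lemma~\ref{lem:split} recursively until every province is a single face. List the initial provinces in any order, and repeatedly replace each province by the sequence of its children. This gives a linear ordering $\prec$ of the faces of $H$ in which every province of the construction is an interval. Every bank lies in an arc of an initial province or in a new arc. Hence item~1 of Lemma~\ref{lem:split} gives, by induction:
\begin{equation}\label{eq:mono}
\text{if $\sigma$ precedes $\sigma'$ on a bank, then the face of $\sigma$ does not come after the face of $\sigma'$.}
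\end{equation}

The ribbons of the construction are pairwise vertex-disjoint. Indeed, those of Claim~\ref{cl:core} are disjoint, and each later one uses only vertices that are still inner when it is created. We \emph{place} every vertex $v$ of $H$ in an incident face $\phi(v)$. If $v$ is an end of an edge of a ribbon, let $\phi(v)$ be the face of a side of such an edge, and say that $v$ is placed on the bank containing this side. Otherwise choose $\phi(v)$ arbitrarily. Order $V(H)$ according to $\phi$ and $\prec$, breaking ties arbitrarily.

Call an $r$-twist \emph{strict} if all its ends are placed in distinct faces. At most three vertices are placed in a face, so the paths $P_3,P_6,\dots$ of any $r$-twist form a strict one. It is therefore enough to bound the size of strict twists.

\begin{claim}\label{cl:ribbon}
Let $(\Gamma,F)$ be a ribbon of the construction, of width $w'$. At most $4w'$ paths of a strict $r$-twist meet $\Gamma$ and avoid the exceptional set of the ribbon.
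\end{claim}

\begin{proof}[Proof of Claim~\ref{cl:ribbon}]
By (R1), both ends of each such path are placed on banks of this ribbon. Divide the paths into four classes according to the banks of their first and second ends. Consider one class, with ends $u_1<\dots<u_m<v_1<\dots<v_m$. By strictness and~\eqref{eq:mono}, ends placed on the same bank are placed at sides that appear along this bank in the same order. We now use Observation~\ref{obs:bank}.

If all the ends are on one bank, then $\rt(u_1),\dots,\rt(u_m),\rt(v_1),\dots,\rt(v_m)$ is monotone along $\Gamma$. So every span contains $\rt(u_m)$.

Otherwise the sequences $(\rt(u_j))_j$ and $(\rt(v_j))_j$ are monotone in opposite directions. Then no span lies entirely before another. The spans are pairwise intersecting subpaths of a path, so they have a common vertex.

In both cases (R2) gives $m\leq w'$.
\end{proof}

We say that a path \emph{leaves} a province $D$ if exactly one of its ends is placed in a face of $D$.

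\begin{claim}\label{cl:leave}
For every province $D$ of the construction, $\Ocal(r^3)$ paths of a strict $r$-twist avoid $C$ and leave $D$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{cl:leave}]
Let $W$ consist of the vertices of $H$ with a copy on a gap of $D$, together with the hairs of those ends of arcs of $D$ that belong to a ribbon. Then $|W|\leq 2L+2+4(h+1)$. Each arc of $D$ is a subpath of an arc of an initial province, or of a new arc created along some ear. Consider the at most two ears that arise in this way. We show that every path $P$ that avoids $C$ and leaves $D$ meets $W$ or one of these ears.

One end of $P$ is incident with a face of $D$, and the other with a face outside $D$. Consecutive vertices of $P$ share a face, so some vertex $x$ of $P$ is incident with faces of both kinds. Hence some edge $e$ at $x$ has exactly one of its two faces in $D$, and so exactly one side $\sigma$ on the boundary of $D$.

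If $\sigma$ is undirected, then $x\in W$. Suppose that $\sigma$ lies on an arc of $D$. As $P$ avoids $C$, the edge $e$ belongs to one of the two ears or to the forest of a ribbon. In the first case we are done. In the second, the arc contains only one of the two sides of $e$, so it has an end between them on their bank. By Observation~\ref{obs:bank}, the hair of this end contains $e$. Thus $x\in W$.

The ends of each of the two ears are in the exceptional set of its ribbon. By Claim~\ref{cl:ribbon}, each ear therefore meets at most $2L+2+4w$ paths of the twist. The total is at most $|W|+2(2L+2+4w)=\Ocal(r^3)$.
\end{proof}

Now consider a strict $r$-twist. By Claims~\ref{cl:core} and~\ref{cl:ribbon}, the number of its paths that meet $C$ is at most $|X|$ plus $4(4r+1)$ times the number of cores. This is $\Ocal((g+1)r^2)$. Discard these paths, and suppose that some path remains.

A remaining path lies in one face of $C$, so both its ends are placed in the same initial province. Choose a minimal province $D$ in which both ends of some remaining path are placed. By strictness, $D$ is not a single face. Since $D$ is an interval of $\prec$, every remaining path has an end placed in $D$. By the minimality of $D$, every remaining path then leaves one of the at most three children of $D$. Claim~\ref{cl:leave} bounds the number of these paths by $\Ocal(r^3)$. Hence $\tau_r(H)=\Ocal(r^3+gr^2)$.
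\end{proof}

\section{Conclusions, extensions, and open problems}\label{sec:concl}

We proved that shallow models of bounded congestion in a proper minor-closed class have bounded stack number. By Lemma~\ref{lem:model}, these graphs even have $\tau_r$ bounded by a polynomial in $r$. Together with Lemma~\ref{lem:sum}, this shows that the stack number stays bounded when taking models and taking clique-sums are alternated any fixed number of times. We leave the following questions open.

\begin{itemize}
\item We made no attempt to optimize the exponents. Do planar graphs have $\tau_r=\Ocal(r)$? The cubic term in Theorem~\ref{thm:surf} comes only from Lemma~\ref{lem:ribbon}.
\item Our ordering depends on $r$. Is there a function $f$ such that every planar graph has a single ordering whose $r$-twists have size at most $f(r)$ for all $r$?
\item Suppose that the radius in Definition~\ref{def:model} is measured in $H$, and each $B_v$ is only required to be connected. Models of this kind occur for $k$-matching-planar graphs~\cite{HKW}. Theorem~\ref{thm:main} fails for them, since a grid with a universal vertex then hosts large cliques with congestion two. Does it still hold for planar hosts?
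\item Do graphs of bounded degree that exclude a fixed induced minor have bounded stack number?
\end{itemize}

\end{document}
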